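\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Khr}{\overline{\mathit{Kh}}}
\newcommand{\hfk}{\widehat{\mathit{HFK}}}
\newcommand{\hf}{\mathit{HF}}

\title{Khovanov homology and the $(3,5)$ torus knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Khovanov homology over $\Z/2\Z$ detects the torus knot $T(3,5)$. More generally, we list the knots whose reduced Khovanov homology has dimension at most $7$, apart from possible $7$-dimensional examples with the Alexander polynomial of $T(3,4)$. The proof plays the spectral sequences from Khovanov homology against a taut foliation of the branched double cover, which we build from a pseudo-Anosov flow using normal surfaces.
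\end{abstract}

\maketitle

\section{Introduction}

Baldwin, Hu, and Sivek \cite{bhs} showed that $T(2,5)$ is the only knot whose reduced Khovanov homology over $\F=\Z/2\Z$ has dimension $5$ and lies in one positive $\delta$-grading, where $\delta=q/2-h$. We drop the hypothesis on gradings and raise the dimension to $7$.

\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a knot with $\dim\Khr(K;\F)\le7$. Then either $K$ is, up to mirroring, the unknot or one of
\[T(2,3),\quad 4_1,\quad T(2,5),\quad T(3,4),\quad 5_2,\quad T(2,7),\quad T(3,5),\]
or else the dimension is exactly $7$ and $\Delta_K=\Delta_{T(3,4)}$.
\end{theorem}

We know of no knot of the second kind, but we have not been able to rule one out, so this stops short of a complete classification. The gap does not affect detection. Such a knot has determinant $3$, whereas the $7$-dimensional knots in the list, namely the last three, have determinants $7$, $7$ and $1$.

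\begin{corollary}
If $K$ is a nontrivial knot with $\det(K)=1$ and $\dim\Khr(K;\F)\le7$, then $K=T(3,\pm5)$. Bigraded Khovanov homology over $\F$ detects $T(3,5)$ and each of the other knots listed above.
\end{corollary}

The detection theorems for the unknot, the trefoils, $4_1$, the cinquefoils and $5_2$ \cite{km,bs-trefoil,bdlls,bhs,frw,bs-nonfibered} concern genus at most $2$, and those for the cinquefoils depend on the hyperelliptic involution. The knot $T(3,5)$ has genus $4$, where there is no such symmetry to exploit.

\subsection{Proof outline}
We first compare four spectral sequences, due to Bar-Natan and Turner, Ballinger, Daemi, and Nahm. In genus at least $2$, and away from the exceptional case, they force $K$ to be an L-space knot resembling one of the listed torus knots.

Next we show that the branched double cover $\Sigma(K)$ is an L-space. For $T(3,5)$, the Ozsv\'ath--Szab\'o spectral sequence gives only $\dim\widehat{\hf}(\Sigma(K))\le7$. However, it also confines the reduced Floer homology to one parity. The Casson invariant, which we can read from the Jones polynomial and the signature, then shows that this group vanishes. The following theorem supplies the contradiction in the hyperbolic case.

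\begin{theorem}\label{thm:cover}
If $K$ is a hyperbolic L-space knot, then $\Sigma(K)$ has a co-orientable taut foliation.
\end{theorem}

The starting point is due to Boyer, Gordon, and Hu \cite{bgh-order}, who used a pseudo-Anosov flow on $\Sigma(K)$ to make its fundamental group act on the line. When the flow is singular, we show that this action has cyclic stabilizers, and we turn it into a foliation. Li \cite{li} obtained taut foliations from left orders in Heegaard genus two by a different method.

\subsection{Other applications}
A nontrivial knot with trivial Jones polynomial must have $\dim\Khr(K;\F)\ge9$, by the corollary. Theorem \ref{thm:cover} also bears on the question of which fibered, strongly quasipositive knots have L-space branched covers, studied in \cite{bbg}.

\subsection{Organization}
Section \ref{sec:flows} concerns stabilizers, and \S\ref{sec:fol} constructs the foliation. The spectral sequence arguments are in \S\ref{sec:floer}, which is independent of the two sections before it. We prove Theorems \ref{thm:cover} and \ref{thm:main} in \S\ref{sec:proof}.

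\section{Pseudo-Anosov flows}\label{sec:flows}

In this section $Y$ is a closed, orientable, hyperbolic $3$-manifold with a transitive pseudo-Anosov flow that has a singular orbit. The group $G=\pi_1(Y)$ acts on the orbit space $\cO\cong\R^2$ and on its ideal circle $\partial\cO$ \cite{fenley-ideal}, preserving orientation. Our aim is the following.

\begin{theorem}\label{thm:stab}
Each nontrivial element of $G$ fixes finitely many points of $\partial\cO$, and each point of $\partial\cO$ has cyclic stabilizer.
\end{theorem}

Write $s(x)$ and $u(x)$ for the stable and unstable leaves through $x\in\cO$. Two rays make a \emph{perfect fit} if they are adjacent sides of a properly embedded product rectangle whose common corner has been removed. A \emph{lozenge} is an open product region with two opposite corners, whose four sides make two perfect fits. It contains no singular point, and it contains every point whose leaves cross the two sides at one corner. A \emph{chain} is a sequence of distinct lozenges $L_n$ with corners $x_n,x_{n+1}$.

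We use the following standard facts \cite{fenley-ideal,bfm,bm}. There are no scalloped regions to consider, since $Y$ is atoroidal.
\begin{enumerate}
\item[(O1)] Leaf stabilizers are cyclic. A nontrivial element preserving a leaf fixes exactly one point of it, expanding one leaf through that point and contracting the other.
\item[(O2)] The leaves with a given ideal endpoint form a sequence in which neighbors make perfect fits and leaves two steps apart are nonseparated. Up to $G$, only finitely many leaves are nonseparated from another leaf.
\item[(O3)] An element acting freely on $\cO$ fixes at most two ideal points. If $g\ne1$ fixes a point and its quadrants, then its fixed points are the vertices of a locally finite tree of lozenges. Its fixed ideal points are the endpoints of their leaves and the limits of infinite chains in this tree.
\end{enumerate}

\begin{lemma}\label{lem:interlace}
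Let $y$ lie in a lozenge $L$. Then every lozenge with corner $y$ contains a corner of $L$.
\end{lemma}

\begin{proof}
The two rays bounding a quadrant at $y$ cross two sides of $L$. If the quadrant holds a lozenge, these sides meet inside it. So they do not make a perfect fit, and they meet at a corner of $L$.
\end{proof}

Thus if a corner of one chain lies in a lozenge of another, the chains \emph{interlace} for as long as both continue. Infinite chains which interlace in the same direction have the same limit.

The next lemma is a variant of Barbot's finiteness for simple chains \cite{barbot}.

\begin{lemma}\label{lem:simple}
Let $\mathcal Y$ be a $G$-invariant set of pairs $(y,M)$, where $y$ is a periodic corner of a lozenge $M$. Suppose there are no $(y,M),(y',M')\in\mathcal Y$ such that $y'\in M$ and $M'$ contains the other corner of $M$. Then $\mathcal Y/G$ is finite.
\end{lemma}

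\begin{proof}
Choose a Markov partition, and discard the finitely many closed orbits meeting the boundaries of its rectangles. Take four copies of each rectangle, one for each quadrant direction. Each element of $\mathcal Y/G$ determines a directed cycle in the resulting transition graph, and different elements give different cycles.

By hypothesis, no point in a given copy lies in the chosen quadrant of another. Distinct periodic points do not share a leaf. So the stable and unstable coordinates order these points oppositely. Thicken the graph to a compact surface, attaching incoming bands in the order given by one coordinate and outgoing bands in the reverse of the order given by the other. Any finite set of our cycles is then realized by disjoint, essential, pairwise nonisotopic simple closed curves. This bounds their number.
\end{proof}

For Anosov flows which are not $\R$-covered, the analogue of the next result follows from \cite{fenley-qg}.

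\begin{proposition}\label{prop:finite}
No nontrivial element of $G$ fixes every corner of an infinite chain.
\end{proposition}

\begin{proof}
Suppose $g\neq1$ fixes the corners $x_n$ of a chain $(L_n)_{n\ge0}$. An element taking $x_i$ to $x_j$ normalizes the maximal cyclic subgroup containing $g$, and so belongs to it. Hence each $G$-orbit contains only finitely many $x_n$. After dropping some terms, we may assume that the leaves through the $x_n$ are regular and are not nonseparated from any leaf. Then $L_{n-1}$ and $L_n$ occupy opposite quadrants at $x_n$. The chain converges to a point $\xi\in\partial\cO$. This is not the endpoint of a leaf, since such a leaf would cross both $s(x_n)$ and $u(x_n)$ for large $n$.

Let $H$ be the stabilizer of $\xi$. Call the $H$-translates of the leaves $s(x_n)$ and $u(x_n)$ \emph{marked}, and call the side facing $\xi$ the front. Each marked leaf $\ell$ makes a perfect fit with a marked leaf $\eta\ell$ in front of it. We may suppose that this happens at the right end of stable leaves and at the left end of unstable ones.

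\emph{Step 1: each crossing of marked leaves $s$ and $u$ begins a chain converging to $\xi$.} Since $u$ does not cross $\eta s$, the right endpoint of $s$ is nearer to $\xi$ than that of $u$, and the reverse holds on the left. The left endpoint of $\eta s$ is nearer to $\xi$ than that of $u$, equality being excluded by (O2). Likewise the right endpoint of $\eta u$ is nearer than that of $s$. So $\eta s$ crosses $\eta u$, the four leaves bound a lozenge, and we can repeat.

\emph{Step 2: there is a gap.} Singular separatrices are dense, even in the cover which orients the leaves. So some stable leaf crossing $L_0$ has a singular point $p$ to the right of $L_0$. If $s$ were a marked leaf close behind it, the lozenge at $s\cap u(x_1)$ would contain $p$. Thus there is a nonempty maximal open interval $J=(z,z')$ of unmarked stable leaves crossing $L_0$.

\emph{Step 3: some $h\in H\smallsetminus\{1\}$ preserves $J$.} This is clear if $z$ is marked. Otherwise, let marked leaves $s_m$ converge to $z$ from behind. The leaf $u_m=\eta s_m$ crosses all stable leaves between $s_m$ and $s(x_2)$, and so crosses $[z,z']$ in a segment $\sigma_m$. Flow $\sigma_m$ until it has a fixed small length, and use the compactness of $Y$. After passing to a subsequence, we find $k_m\in G$ such that the segments $k_m\sigma_m$ converge to a nondegenerate segment. We may assume that they lie in one product rectangle, which extends beyond their ends, and that they induce the same front directions on it.

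There are marked crossings on $u_m$ arbitrarily near both ends of $\sigma_m$. Take $m,m'$ large. If $k_mu_m\ne k_{m'}u_{m'}$, then a crossing near the front end of the front segment lies in the lozenge of a crossing near the rear end of the other. Their chains interlace, so $k_m\xi=k_{m'}\xi$. The same holds if the two leaves are equal, since they then begin the same sequence of perfect fits. Hence $h=k_{m'}^{-1}k_m\in H$. The gaps $hJ$ and $J$ overlap, so they coincide. Finally, $k_m$ is not eventually constant, since otherwise $s_m$ and $u_m$ would cross inside a fixed rectangle. So we can take $h\ne1$.

\emph{Step 4.} Replace $h$ by a power fixing the quadrants at its fixed points. Between $z$ and the next $h$-invariant leaf in $(z,z']$ lies an $h$-invariant lozenge $M_0$, crossed by all the unstable leaves of $L_0$. By (O3), it begins an $h$-invariant chain $(M_n)$, with corners $y_n$, converging to $\xi$. As before, the $y_n$ represent infinitely many $G$-orbits. By Lemma \ref{lem:simple}, this chain interlaces in the same direction with its translate by some $k\in G$. Then $k\in H$. Following the interlacing backwards, and inverting $k$ if necessary, we get $ky_m\in M_0$ for some $m\ge1$.

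Every $y_n$ with $n\geq1$ now lies inside a lozenge, so it is regular, and $M_{n-1},M_n$ are opposite there. Thus $u(y_m)$ separates the unstable leaves of $L_0$ from $\xi$, and so it crosses some $s(x_n)$. Translates of $s(x_n)$ by powers of $h$ converge to $s(y_m)$. Therefore $ks(y_m)\in J$ is a limit of marked leaves, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
The first claim follows from (O3) and Proposition \ref{prop:finite}. Let $H$ be the stabilizer of $\xi\in\partial\cO$. If $\xi$ is the endpoint of a leaf, then $H$ acts by translations on the sequence in (O2), with cyclic kernel. Otherwise, nontrivial elements of $H$ act freely on $\cO$, and so fix at most one point of the line $\partial\cO\smallsetminus\{\xi\}$. Then $H$ is metabelian by Solodov's theorem \cite[\S2.2]{navas}. In both cases $H$ is a solvable subgroup of $G$, hence cyclic.
\end{proof}

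\section{Normal surfaces and taut foliations}\label{sec:fol}

This section is devoted to our main technical result.

\begin{theorem}\label{thm:fol}
Let $Y$ be a closed, orientable, hyperbolic $3$-manifold. Suppose that $G=\pi_1(Y)$ acts on $\R$ by increasing homeomorphisms commuting with $t\mapsto t+1$, that point stabilizers are cyclic, and that nontrivial elements have discrete fixed sets. Then $Y$ has a co-orientable taut foliation.
\end{theorem}

We will construct equivariant families of surfaces in $\tilde Y$ which minimize weight minus $\Lambda$ times Euler characteristic, and increase $\Lambda$ from $0$ to $\infty$. The cut-and-paste arguments are modeled on those for the Thurston norm \cite{oertel}, and the fronts below on the heteroclinic minimizers of Aubry--Mather theory \cite{bangert}.

\subsection{Minimizers}
Fix a one-vertex triangulation of $Y$. We work in $\tilde Y\cong\R^3$ or in its quotient by an infinite cyclic subgroup. The \emph{weight} $w$ of a surface counts its intersections with the edges. Fix $\Lambda>0$ and put
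\[F=w-\Lambda\chi.\]
A compact connected surface with $F<0$ is a disk or a sphere.

A \emph{cut} is a closed codimension-zero submanifold $E$ whose boundary is transverse to the triangulation and has no compact component. A \emph{competitor} for $E$ is a submanifold $X$ which agrees with $E$ outside a compact set, up to normal isotopy, and has no closed boundary component with $F<0$. We write $F(X)-F(E)$ and $\chi(X)-\chi(E)$ for the finite differences between their boundaries. We say $X$ \emph{improves} $E$ if $F(X)<F(E)$. A \emph{minimizer} is a cut which cannot be improved. Closed boundary components bound and can be erased, so it is enough to test competitors which are cuts.

By Haken's normalization procedure, a minimizer is isotopic, in the complement $V$ of the $1$-skeleton, to a cut with normal boundary. This boundary is incompressible in $V$. We consider normal cuts up to normal isotopy, and write $E\le E'$ if $E$ can be normally isotoped into $E'$. A sequence of them \emph{converges} if it is eventually constant in each tetrahedron.

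We record three elementary facts. First, a limit of minimizers is a minimizer. Indeed, an improvement can be copied to the terms of the sequence, and any closed component this creates has large weight.

Second, if a minimizer $E\subset\tilde Y$ is invariant under $g\ne1$, then its image $\bar E\subset\tilde Y/\langle g\rangle$ is a minimizer. Otherwise, lift an improvement and keep $n$ periods of it. The gain is linear in $n$, while the truncation has bounded cost and creates boundedly many closed components.

Third, if cuts $E\subset X\subset E'$ are competitors for each other, then $H_0(X,E)=H_3(E',X)=0$. Hence
\begin{equation}\label{eq:chi}
\chi(X)-\chi(E)\le 2b_2(X,E)\le 2b_2(E',E).
\end{equation}

Two transverse surfaces cut each other into pieces called \emph{patches}. Below, a surgery includes erasing any resulting spheres with $F<0$.

\begin{lemma}\label{lem:surgery}
Let $E$ be a cut, and let $X$ be a competitor for some cut. Suppose that only finitely many patches of $\partial E$ and $\partial X$ have weight less than $\Lambda$. After finitely many surgeries on $X$ along disk patches of $\partial E$, none of which increases $F(X)$, one of the following holds:
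\begin{enumerate}
\item[(a)] surgery along a disk patch of $\partial X$ of weight less than $\Lambda$ improves $E$;
\item[(b)] every compact patch has $F\ge0$.
\end{enumerate}
In case (b), neither $X\cap E$ nor $X\cup E$ has a closed boundary component with $F<0$.
\end{lemma}

\begin{proof}
Suppose (b) fails, and take a disk patch $D$ of least weight. If $D\subset\partial X$, then surgery on $E$ along $D$ lowers $F$ by $2(\Lambda-w(D))$ before any erasing. So unless (a) holds, $\partial D$ bounds a disk in $\partial E$ of weight at most $w(D)$. Passing to an innermost disk, we may assume $D\subset\partial E$.

Now surger $X$ along $D$. This lowers $F$ by $2(\Lambda-w(D))$. If a sphere $D\cup D'$ splits off, then $D'$ contains a disk patch, so $w(D')\ge w(D)$, and erasing the sphere costs no more than we gained. The only other possibility is that a whole closed component of $\partial X$ disappears, which does not increase $F$. There are now fewer patches of weight less than $\Lambda$.
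\end{proof}

We will combine this with the identity $F(X\cap E)+F(X\cup E)=F(X)+F(E)$, read in terms of differences. The finiteness hypothesis holds if $X$ and $E$ are nested outside a compact set. It can also be arranged if, outside a compact set, the places where $X$ extends beyond $E$ are far from those where $E$ extends beyond $X$, and the boundaries are parallel elsewhere. In that case, let them cross far from both kinds of place, and remove the patches which contain neither.

Applying the same surgeries to a spanning disk gives the following.
\begin{enumerate}
\item[(D)] Let $E$ be a minimizer. If a curve in $\partial E$ bounds an embedded disk of weight $L<\Lambda$ which meets $\partial E$ in closed curves, then it bounds a disk of weight at most $L$ in $\partial E$.
\end{enumerate}

For minimizers $E\le E'$, write $E\preceq E'$ if $\chi(X)\le\chi(E')$ for every minimizer $X$ between them which is a competitor for $E'$. To show that this is transitive, we need a lemma about annuli.

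\begin{lemma}\label{lem:annulus}
Let $E$ be a minimizer, and let $A\subset V$ be an annulus with $A\cap\partial E=\partial A$ whose core is essential in $V$. If no component of $\partial A$ bounds a disk of weight at most $\Lambda$ in $\partial E$, then $A$ is parallel in $V$ into $\partial E$.
\end{lemma}

\begin{proof}
Suppose not, and make $A$ meet the faces minimally. It meets them in a nonempty set of arcs, each joining two different normal arcs. Two normal arcs on the boundary of one region of a triangle are joined by a segment of an edge. So surgery along $A$, which preserves $F$, creates an arc with both ends on one edge. By hypothesis, the surgery creates no sphere with $F\le0$. We can therefore improve $E$, by removing this arc or erasing the closed component containing it.
\end{proof}

\begin{lemma}\label{lem:trans}
If $E\preceq E'\preceq E''$, then $E\preceq E''$.
\end{lemma}

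\begin{proof}
Suppose $X$ violates $E\preceq E''$, and choose it so that $\partial X\cap\partial E'$ has the fewest curves. Surgery on $X$ along a least-weight disk patch lying in $\partial E'$, of weight at most $\Lambda$, would give another violation with fewer curves. By the proof of Lemma \ref{lem:surgery}, no disk patch has weight less than $\Lambda$, and none in $\partial E'$ has weight $\Lambda$. No disk patch of $\partial X$ inside $E'$ has weight $\Lambda$ either, since surgery along it would contradict $E\preceq E'$.

In particular, the intersection curves are essential in $V$. By Lemma \ref{lem:annulus}, an annulus patch of $\partial X$ of weight zero would be parallel into $\partial E'$, and an outermost one could be removed. So there are none.

Put $P=X\cap E'$ and $Q=X\cup E'$. These are competitors for $E'$ and $E''$. Additivity gives $F(P)=F(E')$ and $F(Q)=F(E'')$, so any closed boundary component has $F=0$. If there is no such component, then
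\[\chi(X)-\chi(E'')=(\chi(P)-\chi(E'))+(\chi(Q)-\chi(E''))\le0,\]
a contradiction. A closed component consists of disks of weight $\Lambda$ and annuli of weight zero. So it lies in $\partial Q$, and is made of two disks in $\partial X$ and an annulus $A\subset\partial E'$. By Lemma \ref{lem:annulus} applied to $P$, the annulus $A$ is parallel to an annulus $A'\subset\partial P$ of weight zero. This contains no patch of $\partial X$. Hence $A\cup A'$ is a closed component of $\partial E'$, which is impossible.
\end{proof}

\subsection{Filtrations}
The product regions between adjacent parallel normal disks of a cut fit together into connected $I$-bundles, called \emph{slabs}. The weight of a slab is the number of edge segments in it. A slab of a minimizer has weight at most $\Lambda$, since otherwise cutting a hole through it would be an improvement. In particular, no two boundary components of a minimizer are parallel.

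Normal surfaces have a \emph{canonical position}, defined as follows. Let $p$ be a point of the surface on an edge $e=[0,1]$. In each triangle containing $e$, parametrize the path formed by the other two sides by $[0,1]$, at constant speed and in the same direction. The normal arc from $p$ ends at some parameter, and we require $p$ to be the average of these parameters. This is the fixed point equation of a $\frac12$-contraction in the supremum norm. So it has a unique solution, which varies continuously under convergence.

The contraction preserves the weak order of points on each edge. Two points of disjoint surfaces can coincide only if all their neighbors do, that is, only if their components are parallel. Similarly, only a vertex link can reach a vertex. Thus if $E\le E'$ are minimizers in canonical position, then $E\cap e\subset E'\cap e$ for every edge $e$. If $E\ne E'$, the lengths differ for some $e$.

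Say that $E\le E'$ are \emph{parallel} in a tetrahedron if the region between them there consists of products, each joining a disk of $\partial E$ to a parallel disk of $\partial E'$. A \emph{filtration} is an increasing family $(E_t)_{t\in\R}$ of normal cuts of $\tilde Y$ with $gE_t=E_{gt}$, satisfying the following condition. Each tetrahedron has finitely many \emph{critical levels} $a_1<\dots<a_m$ such that it misses $E_t$ for $t<a_1$, it lies in $E_t$ for $t\ge a_m$, and the cuts with $t\in[a_i,a_{i+1})$ are parallel in it. Write $E_{a^-}$ for the limit from below. The filtration is \emph{$\Lambda$-minimal} if every $E_t$ is a minimizer.

For a level $a$, bars will denote images in $\tilde Y/\mathrm{Stab}(a)$. Only finitely many tetrahedra of this quotient are critical at $a$, so $\bar E_{a^-}$ and $\bar E_a$ are competitors for each other. In a $\Lambda$-minimal filtration they therefore have the same $F$. The weight and Euler characteristic of a normal surface are sums of contributions from its disks, and in each tetrahedron the jumps in these sums add up to zero. Hence
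\begin{equation}\label{eq:euler}
\sum_{a\in\R/G}\big(\chi(\bar E_a)-\chi(\bar E_{a^-})\big)=0,
\end{equation}
where only finitely many terms are nonzero.

\begin{lemma}\label{lem:bound}
The number of critical levels of a tetrahedron in a $\Lambda$-minimal filtration, and the number of disks of each cut in it, are bounded independently of the filtration and of $\Lambda$.
\end{lemma}

\begin{proof}
In a tetrahedron, the disks of all the cuts form at most five stacks. It suffices to bound the number of places where the co-orientation reverses within a stack. Each reversal lies in a slab of some $E_a$ or $E_{a^-}$, and this slab consists of reversals. It can end only at one of the regions between stacks, of which there are at most six in each tetrahedron. So modulo $G$ there are boundedly many such slabs, with bounded total boundary length. We must bound their weights.

Take a simple closed curve in the base of such a slab, passing through an edge, and cut the slab along it. This preserves $\chi$ and lowers $w$, so it must create a sphere. Therefore the curve is two-sided and its copies bound disks in the boundary of the cut. It follows that one side of the slab lies in a disk bounded by one of its boundary curves. Up to $G$ and isotopy in $V$ there are finitely many possibilities for this curve, so it has a spanning disk of weight at most a universal constant $L$. If $\Lambda>L$, then (D) bounds the weight of the slab by $L$. If $\Lambda\le L$, we already have this bound.
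\end{proof}

Fix a finite set $\mathcal D$ of tetrahedra representing the $G$-orbits. We may shift a filtration by any integer, since the action commutes with $t\mapsto t+1$.

\begin{lemma}\label{lem:compact}
Let $(E^n_t)$ be $\Lambda_n$-minimal, with $\Lambda_n\to\Lambda\in(0,\infty]$. Shift each so that its largest critical level in $\mathcal D$ lies in $[0,1]$. Along a subsequence, the critical levels in $\mathcal D$ are bounded, and the cuts converge for all but countably many $t$ to those of a filtration. This is $\Lambda$-minimal if $\Lambda<\infty$. If $\Lambda=\infty$, its cuts are bounded by planes.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bound}, we may assume that the combinatorial pattern in $\mathcal D$ is constant and that the critical levels converge in $[-\infty,1]$. We obtain a limiting family, which we make continuous from the right. It has a $G$-invariant limit $E_{-\infty}\ne\tilde Y$ as $t\to-\infty$. If $\Lambda<\infty$, all these cuts are minimizers. If $\Lambda=\infty$, their boundaries are incompressible by (D), so they are unions of planes. They are then minimizers for $F=-\chi$.

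In either case $F(\bar E_a)=F(\bar E_{a^-})$ for all $a\in\R$. The count giving \eqref{eq:euler} now shows that the closed surface $\partial E_{-\infty}/G$ has $F=0$. But each of its components has $F>0$: it has positive weight, it is not a sphere, and if $\Lambda=\infty$ it is incompressible in a hyperbolic manifold. So $E_{-\infty}$ is empty, and no critical level escaped to $-\infty$.
\end{proof}

\subsection{Increasing the parameter}
Call a nested pair of normal cuts \emph{taut} if neither is improved by a competitor lying between them.

\begin{lemma}\label{lem:sweep}
Consider a nested family of normal cuts of $\tilde Y$. Suppose that, for every ball $B$, each member belongs to a finite increasing sequence of members with the following properties: the first misses $B$, the last contains $B$, and each consecutive pair is either taut or parallel in all tetrahedra meeting $B$. Then every member is a minimizer.
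\end{lemma}

\begin{proof}
By Lemma \ref{lem:surgery} and symmetry, it suffices to exclude an improvement $X\supset Z_0$ of a member $Z_0$. Let $S$ be the compact part of $\partial X$ which leaves $\partial Z_0$. Choose a ball $B$ containing the modification. Since the members are normal, we can also make $B$ contain every compact subsurface of their boundaries which has weight less than $2\Lambda$ and boundary in $S$. Let $Z_0\le\dots\le Z_m\supset B$ be as in the hypothesis. For a parallel pair, a competitor between them supported in $B$ lies in a product. It cannot lower $w$, so by \eqref{eq:chi} it is not an improvement.

We claim that each $Z_i$ has an outward improvement supported in $B$, whose boundary consists of parts of $S$ and pieces parallel to $\partial Z_i$. Given such an $X$ for $Z_i$, apply Lemma \ref{lem:surgery} with $E=Z_{i+1}$. All the surgeries take place in $B$. In case (a), the disk cannot lie between $Z_i$ and $Z_{i+1}$, so it gives the required improvement of $Z_{i+1}$. In case (b), $X\cap Z_{i+1}$ does not improve $Z_i$, so $X\cup Z_{i+1}$ improves $Z_{i+1}$. This proves the claim, which is absurd for $i=m$.
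\end{proof}

We now treat levels with nontrivial stabilizer. Let $Z\le Z'$ be minimizers invariant under $g\ne1$, whose images in $\tilde Y/\langle g\rangle$ are competitors for each other. Choose $\rho\colon\tilde Y\to\R$ with $\rho\circ g=\rho+1$. A \emph{front} is a cut $X$ with $Z\subset X\subset gX\subset Z'$ which, outside a compact set, agrees with $Z'$ where $\rho<0$ and with $Z$ where $\rho>0$. Here boundaries may run together.

\begin{lemma}\label{lem:front}
If $\bar Z\preceq\bar Z'$, then there is a normal front $X$ such that the pair $g^{-1}X\le X$ is taut, and $X$ maximizes $\chi$ among the cuts between them which are competitors with the same $F$. Conversely, if some front $X$ is a minimizer with $Z\preceq X$, then $\bar Z\preceq\bar Z'$.
\end{lemma}

\begin{proof}
We get a front from $Z\cup(Z'\cap\{\rho\le0\})$ by erasing closed components. Any two fronts are competitors, and $F(gX)-F(X)=F(\bar Z')-F(\bar Z)=0$. Also, $F$ is bounded below on fronts. Indeed, adding $Z'\cap\{\rho\ge n\}$ for large $n$ turns a front into a competitor for $Z'$ at bounded cost.

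Consider the fronts whose $F$ is sufficiently close to the infimum. They can be taken normal, and the reversals of the family $(g^iX)$ form slabs of weight at most $\Lambda+1$. Otherwise an innermost normalizing move or a hole in a slab, performed equivariantly, would lower $F$ by a definite amount. The count in Lemma \ref{lem:bound} now shows that $X$ has boundedly many disks in each tetrahedron. It also shows that $X$ is parallel to $gX$ in all but boundedly many tetrahedra, which lie within a bounded distance of those where $Z$ and $Z'$ differ.

Restrict to those fronts which agree with $Z$ where $\rho>0$. Such a front consists of boundedly many transitions of bounded size, separated by long stretches on which it agrees with invariant normal sets $T_j$ from a finite list. Relative to a fixed front, the pair $(F,-\chi)$ therefore takes values of the form
\[b+\sum_j n_j\big(F(\bar T_j)-F(\bar Z'),\ \chi(\bar Z')-\chi(\bar T_j)\big),\qquad n_j\in\Z_{\ge0},\]
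with $b$ in a finite set. The vectors in the sum are lexicographically nonnegative, since $\bar Z\preceq\bar Z'$ and $\partial\bar T_j$ contains no sphere. So some $X$ attains the lexicographic minimum. Any competing cut between $g^{-1}X$ and $X$ is again a front agreeing with $Z$ where $\rho>0$. This proves the first claim.

For the converse, suppose $\bar T$ violates $\bar Z\preceq\bar Z'$, and let $T$ be its lift. Apply Lemma \ref{lem:surgery} to $T$ and the minimizer $X$. As $\rho$ increases, $T\cup X$ passes from $Z'$ to $T$, and $T\cap X$ passes from $T$ to $Z$. Splice $g^{-n}(T\cup X)$ to $T\cap X$ to get $X_n$. Then $F(X_n)\le F(X)$, and $Z\le X_n\le g^mX$ for some $m$ independent of $n$. But $\chi(X_n)\to\infty$, even after we erase the boundedly many closed components. This contradicts $Z\preceq g^mX$.
\end{proof}

Call a $\Lambda$-minimal filtration \emph{balanced} if, for every $a$, both $\bar E_{a^-}$ and $\bar E_a$ maximize $\chi$ among the minimizing competitors between them. By \eqref{eq:euler}, it is enough that $\bar E_a$ does so for every $a$, or that $\bar E_{a^-}$ does so for every $a$.

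\begin{lemma}\label{lem:open}
A balanced $\Lambda$-minimal filtration is $\Lambda'$-minimal for all $\Lambda'>\Lambda$ close to $\Lambda$.
\end{lemma}

\begin{proof}
At each critical level with nontrivial stabilizer, insert the translates of a front from Lemma \ref{lem:front}. Up to $G$, we now have finitely many consecutive pairs of distinct cuts. The two cuts in each pair are competitors, and both minimize $(F,-\chi)$ lexicographically between them. Since $w$ and $\chi$ are integers, and $\chi$ is bounded above by \eqref{eq:chi}, these pairs remain taut for $\Lambda'$. Apply Lemma \ref{lem:sweep}.
\end{proof}

\begin{proposition}\label{prop:balance}
If there is a $\Lambda$-minimal filtration $(E^0_t)$, then there is a balanced one.
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the set of $\Lambda$-minimal filtrations with $E^0_t\preceq E_t$ and $\bar E^0_t\preceq\bar E_t$ for all $t$. It contains $(E^0_t)$. The critical levels of its members in $\mathcal D$ are bounded above.

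Suppose they are not bounded below. By Lemma \ref{lem:compact}, some member has all of these levels below all those of $(E^0_t)$. Then $E^0_a\le E_{a^-}$ for every $a$. So $\bar E_{a^-}\preceq\bar E_a$ for every $a$, and this member is balanced. From now on, assume that the levels are bounded.

\emph{Step 1: $\mathcal C$ is closed under limits.} Let $(E^n_t)\to(E_t)$. The relation $\preceq$ passes to limits, since a violation can be copied. So $E^0_t\preceq E_t$ for all but countably many $t$, and hence for all $t$ by continuity from the right.

Now let $\mathrm{Stab}(a)=\langle g\rangle$ be nontrivial, with $gt>t$ for $t$ just above $a$. Along a subsequence, $E^n_a\to Z_0$, and $\bar E^0_a\preceq\bar Z_0$. Up to $g$, only finitely many tetrahedra have critical levels $c_n>a$ tending to $a$. Pass to a further subsequence, and group these sequences of levels according to whether they stay a bounded number of $g$-translates apart. Ordering the groups gives invariant minimizers $Z_0\le\dots\le Z_r=E_a$, such that a sequence $c_n$ in the $j$th group yields a front $X=\lim E^n_{c_n}$ between $Z_{j-1}$ and $Z_j$. Since $E^0_{c_n}\to E^0_a$, we have $E^0_a\preceq X$, and so $Z_{j-1}\preceq X$. Lemmas \ref{lem:front} and \ref{lem:trans} now give $\bar E^0_a\preceq\bar E_a$.

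\emph{Step 2: an extremal filtration.} Put all cuts in canonical position. Let $\Phi$ be the integral of the total length of $E_t$ on the edges of $\mathcal D$, over a fixed interval containing all the critical levels in $\mathcal D$. By Lemma \ref{lem:compact} and Step 1, some $(E_t)\in\mathcal C$ maximizes $\Phi$. Suppose it is not balanced. Then at some level $a$, there is a minimizing competitor $\bar Z\ne\bar E_{a^-}$ between $\bar E_{a^-}$ and $\bar E_a$ which maximizes $\chi$. We will produce a larger member of $\mathcal C$.

If $\mathrm{Stab}(a)$ is trivial, put $X=Z$, and let $W$ be the compact region added to $E_{a^-}$ to obtain it. Otherwise, choose the generator $g$ with $gt>t$ for $t$ just below $a$. Take a front $X$ between $E_{a^-}$ and $Z$ from Lemma \ref{lem:front}, and let $W$ be the compact region added to $g^{-1}X$ to obtain $X$. This front is a minimizer, by Lemma \ref{lem:sweep} applied to the filtration with $Z$ and the $g^iX$ inserted.

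Choose a neighborhood $N$ of $W$ which is large compared with $\Lambda$. Then choose $c<a$ so close to $a$ that:
\begin{itemize}
\item no tetrahedron meeting $N$ has a critical level in $[c,a)$;
\item no nontrivial element of $\mathrm{Stab}(a)$ fixes a point of $[c,a)$;
\item $k[c,a)$ misses $[c,a)$ whenever $kN$ meets $N$ and $ka\ne a$.
\end{itemize}
Define
\[E'_t=E_t\cup\bigcup\{kW: k\in G,\ kc\le t<ka\}.\]
Near each added region this agrees with a translate of $X$. The family is increasing, because $kW\subset E_{ka}$. It is equivariant, and it has finitely many critical levels in each tetrahedron.

\emph{Step 3: $(E'_t)\in\mathcal C$.} To see that $E'_t$ is a minimizer, first add the regions from finitely many cosets $k\,\mathrm{Stab}(a)$, in order of increasing $ka$. Each coset takes a minimizer $B\le E_{ka^-}$ to a set $B'$ such that $B'\cap E_{ka^-}=B$ and $B'\cup E_{ka^-}$ is a translate of $X$. Both are minimizers. So Lemma \ref{lem:surgery}, with $E=E_{ka^-}$, shows that $B'$ cannot be improved. A closed component of $\partial B'$ would have large weight, and erasing it would be an improvement, so $B'$ is a cut. Now pass to the limit over finite sets of cosets.

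Adding a single region $kW$ to one of these minimizers is an instance of $\preceq$. Indeed, a violation has slabs of weight at most $\Lambda$, so it is supported in $kN$, and it can be copied to contradict the choice of $X$. A competitor for $E'_t$ which contains $E_t$ also contains a cut obtained from $E'_t$ by removing finitely many regions, one at a time. So $E_t\preceq E'_t$ by Lemma \ref{lem:trans}. The same argument works modulo $\mathrm{Stab}(t)$, where the sets $kN$ embed by our choice of $c$. Thus $(E'_t)\in\mathcal C$, by Lemma \ref{lem:trans} again.

Finally, $E'_c\ne E_c$, so $E'_c$ is strictly longer on some edge. This persists for $t$ slightly above $c$. Translating the edge into $\mathcal D$, we see that $\Phi$ has increased, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fol}]
Choose a vertex $v\in\tilde Y$ and a point $a\in\R$ with trivial stabilizer. Let $E_t$ be a regular neighborhood of the subcomplex spanned by the vertices $gv$ with $ga\le t$. Every vertex begins both an ascending and a descending infinite edge path. So these are cuts, and they form a filtration with one orbit of critical levels.

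Each edge of $Y$ is a loop, so $v$ has equally many ascending and descending edges. A competing cut between $E_{a^-}$ and $E_a$ crosses all edges of one kind or the other. It therefore has at least their weight. If equality holds, it meets the edges as one of these two cuts does, and it normalizes to that cut without lowering $\chi$. Also $\chi(E_a)=\chi(E_{a^-})$ by \eqref{eq:euler}. The proof of Lemma \ref{lem:open} now shows that the filtration is $\Lambda$-minimal for small $\Lambda>0$.

The set of $\Lambda>0$ admitting a $\Lambda$-minimal filtration is thus nonempty. It is closed by Lemma \ref{lem:compact}, and it has no largest element by Proposition \ref{prop:balance} and Lemma \ref{lem:open}. So it is unbounded, and Lemma \ref{lem:compact} gives a filtration whose cuts are bounded by planes. In canonical position, the components of all $\partial E_t$ and $\partial E_{t^-}$ form a $G$-invariant co-oriented normal lamination.

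The stabilizer of a leaf or complementary region preserves a bounded set of levels, so it is cyclic. Hence the leaves in $Y$ are planes and $\pi_1$-injective annuli. Each complementary region is irreducible, with cyclic fundamental group. Outside a compact set, it is a product joining an inward co-oriented leaf to an outward one. It is therefore either a product or a bundle over $S^1$ whose fiber is an ideal polygon with alternately co-oriented sides. Fill the former with product foliations and the latter with monkey saddles \cite[Chapter 4]{calegari}. The resulting foliation is co-orientable and has no compact leaf, so it is taut.
\end{proof}

\section{Floer homology and gradings}\label{sec:floer}

In this section we prove the following. Coefficients are in $\F$ unless stated otherwise.

\begin{theorem}\label{thm:floer}
Suppose $K$ has genus $g\ge2$ and $\dim\Khr(K)\le7$. If the dimension is $7$, suppose also that $\Delta_K\ne\Delta_{T(3,4)}$. Then, up to mirroring, $K$ is an L-space knot with the Alexander polynomial of $T(2,5)$, $T(2,7)$, $T(3,4)$ or $T(3,5)$, and $\Sigma(K)$ is an L-space.
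\end{theorem}

Each of the following spectral sequences pairs off some members of a bigraded basis of $\Khr(K)$, and the rest survive. We call a generator even or odd according to $h$, and use the convention $\sigma(T(2,3))=-2$.
\begin{enumerate}
\item[(K1)] The Bar-Natan spectral sequence \cite{turner} has pairs $(h,\delta)\to(h+1,\delta+k)$ with $k\ge0$. There is one survivor, at $(0,s/2)$. If $K$ is strongly quasipositive, then $s=2g$.
\item[(K2)] The $E(-1)$ spectral sequence \cite{ballinger} has pairs $(h,\delta)\to(h+2k+3,\delta+k)$ with $k\ge0$. There is one survivor, and it has $q=3h$, that is, $h=2\delta$.
\item[(K3)] Daemi's spectral sequence \cite{daemi}, over a field of characteristic $2$, has pairs $(h,\delta)\to(h+r,\delta-1)$ with $r\ge2$. All survivors have $\delta=-\sigma(K)/2$.
\item[(K4)] Nahm's spectral sequence \cite{nahm} converges to $\hfk(K)$. Its pairs have adjacent $\delta$-gradings and opposite parity. On survivors, $\delta$ agrees with $A-M$ up to a shift, and $h\equiv M\pmod2$.
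\end{enumerate}
The spectral sequence in (K4) is the reduction modulo $X=U^{1/2}$ of a minus version over $\F[X]$. This starts from $\Khr(\overline K)\otimes\F[X]$ and computes the knot Floer complex with both variables set equal to $X$.

The location of the survivors in (K3) comes from the index formula in \cite{daemi}. The plane Floer homology of $\Sigma(K)$ lies in one degree. It is identified with the homology of the cube by cobordism maps, whose degrees involve half the signatures of the cobordisms. By the Gordon--Litherland formula \cite{gl}, the resulting $\delta$-grading is $\pm\sigma(K)/2$ plus a function of the numbers of positive and negative crossings. Diagrams of the unknot show that this function is zero, and the trefoil fixes the sign.

We also need some classical properties of the Jones polynomial $V_K(t)=\sum(-1)^ht^{h+\delta}$. We have $V_K'(1)=0$, $V_K''(1)=-3\Delta_K''(1)$ and $V_K(i)=\pm1$, and $|V_K(e^{\pi i/3})|^2$ is a power of $3$ \cite{jones,lm}.

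\begin{lemma}\label{lem:genus2}
A fibered knot of genus $2$ with $\dim\hfk(K,1)=1$ is $T(2,\pm5)$.
\end{lemma}

\begin{proof}
By \cite{bvv}, the monodromy is right- or left-veering, and $\Delta_K=1\pm(t^2-t-t^{-1}+t^{-2})$. Both polynomials are irreducible, so the argument of \cite[Lemma 3.2]{bhs} shows that $K$ is not a satellite. If $K$ were hyperbolic, its monodromy would have nonzero fractional Dehn twist coefficient and no interior fixed points \cite{ni-fixed,gs}. No genus-$2$ knot in $S^3$ has such a monodromy \cite[Theorem A]{frw}.
\end{proof}

\begin{lemma}\label{lem:stair}
Under the hypotheses of Theorem \ref{thm:floer}, $K$ or its mirror is an L-space knot. The first half of its staircase is $(1,g-1)$, $(1,1,1)$, $(1,2,1)$ or $(1,2,2)$.
\end{lemma}

\begin{proof}
By (K4), $\dim\hfk(K)\le7$. The next-to-top Alexander grading has rank at least that of the top one \cite{top}. So the top rank is $1$, and $K$ is fibered \cite{ni-fibered}. By \cite{bvv}, an arrow of length one joins the top generator to a generator with $A=g-1$. These two and their conjugates give four generators of $\Khr(K)$ in one grading $\delta=\alpha$. There are at most three pairs in (K3), so $\alpha=-\sigma(K)/2$.

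Take a reduced knot Floer complex over $\F[U,V]$. An arrow labeled $U^aV^b$ changes $A$ by $a-b$ and $\delta$ by $1-a-b$. By \cite{hrw}, we can choose the basis so that the horizontal and vertical arrows form one path together with cycles carrying local systems, and conjugation preserves this picture. A cycle of length two would have arrows $U$ and $V$, contradicting $\partial^2=0$. So all local systems have rank one.

\emph{Case 1: there is a cycle.} The path has at most three vertices, so the top generator is not on it. The arrow of length one and its conjugate are disjoint edges of different types. Hence the cycle is a hexagon. Conjugation preserves parity and exchanges the edge types, so it is a reflection fixing two vertices. After mirroring, the Alexander gradings around the hexagon are $0,g,g-1,0,1-g,-g$, and the edge from $g-1$ to $g$ is horizontal. Call the first vertex $u'$ and the fourth $u$. Then
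\[\delta(u)=\alpha-g+2,\qquad\delta(u')=\alpha-g+1.\]
The equation $\partial^2=0$ forces an arrow $UV$ from $u$ to $u'$.

Lemma \ref{lem:genus2} gives $g\ge3$. If $g=3$, then $\Delta_K\ne\Delta_{T(3,4)}$ forces $\det(K)=5$. So (K3) has just one pair, namely $u\to u'$, and the seventh generator has $\delta=\alpha$. If $g\ge4$, then (K3) must again pair $u$ with $u'$, and the seventh generator has $\delta\ge\alpha-1$. Either way, $h(u)<h(u')$, and $u,u'$ are the only generators with $\delta\le\delta(u)$. After we set $U=V=X$, they therefore span a subcomplex which is independent of the homogeneous basis, with $\partial u=X^2u'$. In the minus version of (K4), this differential raises the homological grading of $\Khr(\overline K)$. So $h(u)>h(u')$ in $\Khr(K)$, a contradiction.

In the remaining cases there is only a path $v_0,v_1,\dots$ with five or seven vertices. Its first edge is horizontal, and after mirroring, the top generator lies in its first half. With seven vertices, the $\delta$-gradings are $\alpha$ four times, some $\beta$ twice, and $\gamma=\delta(v_3)$. By (K3), $|\beta-\alpha|\le1$. Moreover $|\gamma-\alpha|\le2$, with equality only if $\beta$ lies strictly between $\alpha$ and $\gamma$.

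\emph{Case 2: the top generator is $v_1$.} There are arrows $U^a$ from $v_0$ to $v_1$ and $V^b$ from $v_1$ to $v_2$, with $a=1$ or $b=1$. Their composite must cancel against another composite from $v_0$ to $v_2$. The first arrow of the latter is divisible by $UV$. So its second arrow is the horizontal one from $v_3$ to $v_2$. Thus $a\ge2$ and $b=1$, and there are seven vertices. Now $|\beta-\alpha|\le1$ gives $a=2$. Hence $A(v_0)=A(v_3)=0$ and $g=2$, contradicting Lemma \ref{lem:genus2}.

\emph{Case 3: the top generator is $v_2$.} There are arrows $U^g$ from $v_3$ to $v_2$ and $V$ from $v_2$ to $v_1$. So $\gamma=\alpha+g-1$ and $g\le3$. If $g=3$, then $\beta=\alpha+1$, which gives $A(v_0)=0$ and $\Delta_K=\Delta_{T(3,4)}$. If $g=2$, then $\partial^2=0$ forces an arrow $UV$ from $v_3$ to $v_0$. So $A(v_0)=0$, contradicting Lemma \ref{lem:genus2}.

\emph{Case 4: the top generator is $v_0$.} Now $\tau(K)=g$, so $K$ is strongly quasipositive \cite{hedden}. With five vertices we have the staircase $(1,g-1)$. With seven, let $1,b,c$ be the successive drops in $A$. The bounds on $\beta$ and $\gamma$ leave
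\[(b,c)=(1,1),\ (1,2),\ (2,1),\ (2,2),\ (2,3),\ (2,-1).\]
In the last case $g=2$ and $\det(K)=1$, so $\sigma(K)=0$. Then all generators have $\delta\le0$, contradicting (K1). The other cases are staircases, so $K$ is an L-space knot. The pairs $(1,2)$ and $(2,3)$ give $(g,V_0)=(4,3)$ and $(6,4)$. Both violate Rasmussen's bound $V_0\le\lceil g/2\rceil$ \cite{rasmussen}.
\end{proof}

\begin{lemma}\label{lem:kh}
Under the same hypotheses, either $\Khr(K)$ lies in one $\delta$-grading, or, after mirroring, $\sigma(K)=-2g$ and $K$ has the Alexander polynomial and bigraded Khovanov homology of $T(3,4)$ or $T(3,5)$.
\end{lemma}

\begin{proof}
The staircase $(1,1)$ gives $T(2,5)$ by Lemma \ref{lem:genus2}, and $(1,1,1)$ gives a single $\delta$-grading by (K4). For $(1,g-1)$ with $g\ge4$, the middle generator $w$ has $\delta=\alpha-g+2$, and it needs a partner in (K3). So there are two more generators $u,u'$, paired in (K4). One of them, say $u'$, is the partner of $w$. The other must survive in (K3) or be paired with grading $\alpha$. This forces $g\in\{4,5\}$ and $\delta(u)=\delta(u')+1=\delta(w)+2$.

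In all the remaining cases, $\alpha$ is the largest $\delta$-grading. Since $\alpha\le g$, (K1) gives $\alpha=g$ and $\sigma(K)=-2g$. The $\delta$-gradings are as follows.
\[
\begin{array}{l|l|l}
\text{staircase}&\text{even generators}&\text{odd generators}\\\hline
(1,2)&3,3,2&3,3\\
(1,2,1)&4,4,3,3&4,4,3\\
(1,2,2)&5,5,4,4&5,5,5\\
(1,g-1),\ u\text{ even}&g,g,4,2&g,g,3\\
(1,g-1),\ u\text{ odd}&g,g,3,2&g,g,4
\end{array}
\]

The pairs of (K1) and (K2) form a path from one survivor to the other, together with cycles of length at least four. The path starts at $(h,\delta)=(0,g)$ with a (K2) edge, and ends where $h=2\delta\ge4$. It cannot get there in two steps, since both would have to raise $h$, ending at $(4,g)$. So the path contains all the generators. Call them $p_0,\dots,p_{2m}$.

Let $\iota_l$ be the number of the first $l$ steps which raise $h$, minus the number which lower it. Put $x_l=(h_l-\iota_l)/2$ and $y_l=h_l+\delta_l-3x_l$. Then (K1) edges preserve $x$, (K2) edges preserve $y$, and $x_0=0$. We have $V_K=\sum(-1)^lt^{3x_l+y_l}$ and $x_l+y_l=\delta_l+\iota_l$. So $V_K'(1)=0$ gives $y_{2m}=0$, and then $h_{2m}=2\delta_{2m}$ gives $\iota_{2m}=0$. Telescoping, we find
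\begin{equation}\label{eq:moments}
\sum(-1)^l(\delta_l+\iota_l)=0,\qquad\sum(-1)^l(\delta_l+\iota_l)^2=\tfrac13V_K''(1)=-\Delta_K''(1).
\end{equation}
Thus $\varepsilon=\sum(-1)^l\delta_l$ is the number of descending (K1) steps minus the number of ascending ones. It is also the number of ascending (K2) steps minus the number of descending ones.

In the first four rows $\varepsilon=m$, so all (K2) steps ascend and all (K1) steps descend. Hence each odd generator has $\delta$ at least that of both its neighbors. This is impossible in the fourth row. The first three rows leave these possibilities.
\[
\begin{array}{l|l|l}
(\delta_l)&(h_l)&\\\hline
3,3,3,3,2&0,3,2,5,4&\Khr(T(3,4))\\
3,3,2,3,3&0,3,2,7,6&V_K(i)=3\\
4,4,4,4,3,3,3&0,3,2,5,4,7,6&\Khr(T(3,5))\\
4,4,3,3,3,4,4&0,3,2,5,4,9,8&\text{no pairing as in (K3)}\\
5,5,4,5,4,5,5&0,3,2,7,6,11,10&V_K(i)=-5\\
5,5,5,5,4,5,4&0,3,2,5,4,9,8&V_K(i)=3\\
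5,5,4,5,5,5,4&0,3,2,7,6,9,8&|V_K(e^{\pi i/3})|^2=21
\end{array}
\]
Only the first and third can occur.

It remains to exclude the case where $u$ is odd. Here $\varepsilon=1$, so exactly one (K1) step ascends and exactly one (K2) step descends. The generators $u'$ and $w$ are local minima of $h$. So the ascending (K1) step ends at the remaining even generator $z\ne p_0$, and the descending (K2) step starts at $p_0$ or $z$. It follows that $\iota(u'),\iota(w)\le0$, and that $\iota=\pm1$ at odd generators. Since $\Delta_K''(1)=4g-2$, the equations \eqref{eq:moments} give
\[\sum_{l\text{ even}}\iota_l^2+2(g-4)(1+\iota(u))=2(g-2)\iota(w)+2(g-3)\iota(u').\]
Both sides must vanish. So $(\iota_l)=(0,-1,0,1,0,1,0)$ and $z=p_2$.

If $g=5$, then also $u=p_1$, which has the smallest $h$. But $u$ must be the target of a pair in (K3). If $g=4$, then the pair $u'\to w$ in (K3) forces $u'=p_4$ and $w=p_6$. This gives $V_K=t^4-t+t^2-t^5+t^3-t^9+t^6$, so $V_K(i)=-1-4i$. Both cases are impossible.
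\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:floer}]
By the lemmas above, we need only show that $Y=\Sigma(K)$ is an L-space. If $\Khr(K)$ lies in one $\delta$-grading, its dimension is $\det(K)$, and this follows from \cite{os-branched}. Otherwise, let $T$ be the torus knot in Lemma \ref{lem:kh}.

Use the spectral sequence of \cite{os-branched} in its minus version over $\F[[U]]$; see \cite{mo}. Its second page is $\Khr(K)\otimes\F[[U]]$. So $\hf^-(-Y)$ is the homology of this module with a differential which raises $h$ by at least $2$ and changes the parity of $\delta$. This parity gives the $\Z/2\Z$-grading, up to a shift.

The generators with $\delta=g$ have $h\le5$, and those with $\delta=g-1$ have $h\ge4$. So the differential maps the span of the former to the span of the latter, and vanishes on the latter. The ranks of these spans differ by $\det(K)$, which is the rank of $\hf^-(-Y)$. Thus the kernel of this map is the free part, and its cokernel is the torsion. The torsion therefore has the opposite parity to the towers. Equivalently, $\hf^+_{\mathrm{red}}(-Y)$ lies in even degree. The formula for the suitably normalized Casson--Walker invariant \cite{os-absolute,rustamov} now reads
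\begin{equation}\label{eq:casson}
|H_1(Y)|\,\lambda(-Y)=\dim\hf^+_{\mathrm{red}}(-Y)+\tfrac12\sum_{\mathfrak s}d(Y,\mathfrak s).
\end{equation}
By Mullins's theorem \cite{mullins}, the left side is determined by $V_K$ and $\sigma(K)$. It therefore equals its value for the L-space $\Sigma(T)$, which is $\frac12\sum_{\mathfrak s} d(\Sigma(T),\mathfrak s)$.

The double cover of $B^4$ branched along a pushed-in fiber surface of $K$ is simply connected. Its intersection form is even, with rank $2g$, signature $-2g$ and determinant $\det(K)$. So the form is $-E_6$ or $-E_8$, just as for $T$. We have $4d(Y,\mathfrak s)\ge c_1^2+2g$ for each extension of $\mathfrak s$ \cite{os-absolute}, and these bounds are sharp for $\Sigma(T)$ \cite{os-plumbed}. Hence $\sum d(Y,\mathfrak s)\ge\sum d(\Sigma(T),\mathfrak s)$. Comparing with \eqref{eq:casson}, we conclude that $\hf^+_{\mathrm{red}}(-Y)=0$.
\end{proof}

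\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
The knot $K$ is fibered and strongly quasipositive \cite{ni-fibered,hedden}. Its monodromy has fractional Dehn twist coefficient $1/n$, where $n$ is the number of boundary prongs \cite[Lemma 3.3]{bhs}. So the degeneracy locus of the suspension flow meets a meridian once. Its lift to the double cover meets the lifted meridian twice. As in \cite{bgh-order}, Fried's construction \cite{fried} then gives a transitive pseudo-Anosov flow on $Y=\Sigma(K)$, invariant under the covering involution.

If there is no singular orbit, the weak stable foliation is taut. It is co-orientable because $H^1(Y;\F)=0$.

Suppose there is a singular orbit. Then $Y$ is not Seifert fibered \cite{bf}. The hyperbolic knot $K$ has no essential Conway sphere \cite{lmz}, so $Y$ is hyperbolic by the orbifold theorem \cite{blp}. The action of $\pi_1(Y)$ on $\partial\cO$ extends to an orientation-preserving action of the orbifold group. So its Euler class is fixed by the covering involution. But the involution acts by $-1$ on $H^2(Y;\Z)$, which has odd order. Hence the Euler class vanishes, and the action lifts to $\R$. By Theorem \ref{thm:stab}, the lift satisfies the hypotheses of Theorem \ref{thm:fol}.
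\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $K$ is nontrivial. By (K4), $\dim\hfk(K;\Q)\le7$. If $K$ has genus $1$, then $\dim\hfk(K,1;\Q)\le2$ by \cite{top}. If this dimension is $1$, then $K$ is fibered, so it is a trefoil or $4_1$. The knots for which it is $2$ are classified in \cite{bs-nonfibered}. Apart from $5_2$ and its mirror, they all have $9$-dimensional knot Floer homology.

Now suppose that $K$ has genus at least $2$ and is not in the exceptional case. By Theorem \ref{thm:floer}, after mirroring, $K$ is an L-space knot and $\Sigma(K)$ is an L-space. An L-space has no co-orientable taut foliation \cite{os-genus,bowden,kr}, so $K$ is not hyperbolic by Theorem \ref{thm:cover}. L-space knots are prime \cite{krcatovich}, and the branched double cover of a prime satellite knot is not an L-space \cite{bgh-slope}. Thus $K$ is a torus knot. Its Alexander polynomial identifies it as $T(2,5)$, $T(2,7)$, $T(3,4)$ or $T(3,5)$.
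\end{proof}

\end{document}
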